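\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D (Li--Turaev \cite{LT})}
\newtheorem*{ThmE}{Theorem E (Pesin; Ledrappier--Young \cite{LY}, Sections 2, 3 and Corollary 5.3)}
\newtheorem*{Cor}{Corollary}
\newtheorem*{Conj}{Conjecture (Palis \cite{Pa})}
\newtheorem*{Def}{Definition}
\newtheorem*{Question}{Question}

\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Diff}{\mathrm{Diff}}

\title{Zero exponents, entropy and robust cycles}
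\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Blenders are expected to appear when the entropy is large compared to a Lyapunov exponent. We treat the extreme case of positive entropy and a zero exponent. We prove that on every closed manifold and for every $1\le r\le\infty$, a $C^r$-dense set of diffeomorphisms satisfies the following alternative: either there is a robust heterodimensional cycle, or every ergodic measure of positive entropy is hyperbolic. This is a positive entropy version, in all smooth topologies, of the density conjectures of Palis and Bonatti--D\'iaz. No dominated splitting is assumed and the zero exponent may be multiple. The main step is a $C^\infty$ closing lemma for prevalent diffeomorphisms, which closes an orbit together with a tangent vector. It is obtained from a transversality estimate valid for all invariant measures at once.
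\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Blenders and robust cycles}

A blender, in the sense of Bonatti and D\'iaz \cite{BD96}, is a hyperbolic set whose unstable set robustly meets discs of dimension smaller than the stable dimension. Its main use is to make the following configuration persistent. Throughout, $M$ is a closed smooth manifold.

\begin{Def}
Two hyperbolic periodic orbits with different unstable dimensions form a {\bf heterodimensional cycle} if the unstable manifold of each one meets the stable manifold of the other. The {\bf coindex} is the difference of these dimensions. A diffeomorphism has a {\bf robust cycle} if it has two hyperbolic basic sets with different unstable dimensions whose continuations are related in this way for all $C^1$-close diffeomorphisms.
\end{Def}

A conjecture of Berger, stated in \cite{Bi}, predicts that a basic set is typically a blender when its entropy is large compared to its contraction. Biebler \cite{Bi} proved a measurable version for endomorphisms of the plane. Moreira and Silva \cite{MS}, and Avila, Crovisier and Wilkinson \cite{ACW}, obtained blenders by perturbing large horseshoes. These works start from a hyperbolic set. One would like to know that blenders and cycles are produced by the \emph{failure} of hyperbolicity, as the following conjecture suggests.

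\begin{Conj}
Every $C^r$-diffeomorphism, $r\ge1$, is $C^r$-approximated by diffeomorphisms which are hyperbolic, or have a homoclinic tangency, or have a heterodimensional cycle.
\end{Conj}

For $r=1$, Bonatti and D\'iaz \cite{BD08} conjectured that hyperbolicity and robust cycles are enough. Our first result is an alternative of this form for the measures of positive entropy, in every topology. Recall that an ergodic measure is \emph{hyperbolic} if none of its Lyapunov exponents is zero.

\begin{ThmA}
Let $1\le r\le\infty$. Every $f\in\Diff^r(M)$ is $C^r$-approximated by $C^\infty$-diffeomorphisms $g$ satisfying one of the following:
\begin{itemize}
\item $g$ has a robust cycle;
\item every ergodic measure of $g$ with positive entropy is hyperbolic.
\end{itemize}
\end{ThmA}

Most of what is known on these conjectures concerns $r=1$: see Pujals--Sambarino \cite{PS}, Crovisier--Pujals \cite{CP}, and the recent preprints \cite{X1,X2}. In that topology a non-hyperbolic measure gives a non-hyperbolic periodic orbit, by the lemmas of Ma\~n\'e \cite{Ma} and Franks \cite{Fr}. The perturbations in these lemmas are not $C^2$-small. Among the smooth tools, Katok's closing lemma \cite{Ka} requires a hyperbolic measure, and that of Gan and Shi \cite{GS} requires partial hyperbolicity with one-dimensional center and does not prescribe the multiplier. Li and Turaev \cite{LT} showed that a cycle of coindex one, once it is given, yields blenders and robust cycles in every $C^r$-topology. Our work is to produce this cycle.

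\subsection{Prevalence}

Theorem A comes from an almost sure statement. We use the usual notion of prevalence \cite{KH}, with composition in place of addition.

\begin{Def}
A property holds for a {\bf prevalent} $f\in\Diff^r(M)$ if every neighborhood of the identity in $\Diff^\infty(M)$ carries a compactly supported probability measure such that, for every $f_0\in\Diff^r(M)$, the map $f_0\circ\psi$ has the property for almost every $\psi$.
\end{Def}

Here is the main result.

\begin{ThmB}
Let $3\le r\le\infty$. A prevalent $f\in\Diff^r(M)$ has the following property. If $f$ has a non-hyperbolic ergodic measure of positive entropy, then $f$ is a $C^r$-limit of diffeomorphisms with robust cycles.
\end{ThmB}

Prevalent properties are dense and $\Diff^\infty(M)$ is dense in $\Diff^r(M)$, so the case $r=\infty$ implies Theorem A.

Bochi, Bonatti and D\'iaz \cite{BBD} found non-hyperbolic ergodic measures of positive entropy in a $C^1$-open and dense set of diffeomorphisms with robust cycles. Theorem B is a smooth converse: in any $C^r$-open set where all maps have such measures, robust cycles are open and dense.

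For a $C^\infty$ map there is a measure of maximal entropy \cite{Ne}. In the second case of Theorem A, the results of Katok (\cite{Ka}, see also \cite{ACW}) and Ben Ovadia \cite{BO} on hyperbolic measures therefore give:

\begin{Cor}
Let $1\le r\le\infty$ and let $\mathcal U\subset\Diff^r(M)$ be an open set containing no map with a robust cycle. Then $\mathcal U$ has a dense subset of $C^\infty$ maps $g$ with the following property. If $h_{top}(g)>0$, then $g$ has horseshoes with entropy arbitrarily close to $h_{top}(g)$, and its ergodic measures of maximal entropy are hyperbolic and at most countably many.
\end{Cor}

We do not prove the conjecture of Palis. Nothing is claimed about measures of zero entropy, and the exponents in the second case of Theorem A are not shown to be bounded away from zero. The proof also needs an estimate at all small scales, which is not a $G_\delta$ condition. This leaves the following question.

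\begin{Question}
Does the alternative of Theorem A hold on a residual subset of $\Diff^\infty(M)$?
\end{Question}

\section*{Notations}

Intervals of time are intervals of integers. The scale parameter $L$ is always a power of $2$, and $T:=3L$. Given a map $F$ and a finite partition $\cP$, the \emph{$\cP$-word of $x$ on $I$} is the sequence of atoms containing $F^tx$, $t\in I$. A word, or any other label attached to points, is identified with the set of points carrying it.

A small number $\e>0$ will be chosen in the proof. The constants $C$, and those implicit in $O(\e)$, depend neither on $\e$ nor on the objects chosen after $\e$. Estimates are stated for $\e$ small enough and then for $L$ large enough.

\section{Example}

Let $f=A\times R_\alpha$ on $\mathbb T^2\times\mathbb T$, where $A$ is a linear Anosov map and $R_\alpha$ is the golden rotation. Lebesgue measure is ergodic, has positive entropy and has a zero exponent, and $f$ has no periodic point. A closed pseudo-orbit of length $n$ with jumps at most $\rho$ satisfies $\mathrm{dist}(n\alpha,\ZZ)\le n\rho$, so $n\ge C^{-1}\rho^{-1/2}$.

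This shows the difficulty. To remove a jump of size $\rho$ by a $C^r$-small bump, one needs a ball of radius much larger than $\rho^{1/r}$ which the rest of the orbit avoids. For large $r$ and orbits of this length, counting points gives no such ball. We shall see that for a prevalent map there are closed pseudo-orbits whose length is an arbitrarily small power of $1/\rho$. In the product, all the itineraries of $A$ have the same effect on the central coordinate. After a random perturbation their effects differ, and this can be used to steer.

\section{Formalism and Strategy}

\subsection{The lift and the random perturbation}

Let $N$ be the quotient of $TM$ minus the zero section by $v\sim e\cdot v$, where $e=\exp(1)$. It is a closed manifold of dimension $D=2\dim M$, with a projection $\pi:N\to M$. We embed $M$ and $N$ in some $\RR^q$. For $f\in\Diff^r(M)$, $r\ge3$, the derivative $Df$ induces a $C^2$-diffeomorphism $F$ of $N$. The functions
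$$\varphi(v):=\log\frac{|Df(v)|}{|v|}\in\RR,\qquad \vartheta(v):=\log|v|\in\RR/\ZZ$$
are defined on $N$ and satisfy $\vartheta\circ F=\vartheta+\varphi$. We write $\varphi_t$, $t\in\ZZ$, for the Birkhoff sums of $\varphi$.

Let $\sigma_L:=e^{-\sqrt L}$ and let $X_L$ be a maximal $\sigma_L$-separated subset of $M$. Fix a smooth function $b$ on $\RR^q$, equal to $1$ on $B(0,3/2)$ and supported in $B(0,2)$. For a small $\eta>0$ put
$$V(x):=\eta\sum_L\sum_{p\in X_L}e^{-L^{3/4}}\,b\Big(\frac{x-p}{\sigma_L}\Big)\big(\omega^0_{L,p}+\omega^1_{L,p}(x-p)\big).$$
The entries of the vectors $\omega^0_{L,p}\in\RR^q$ and of the $q\times q$ matrices $\omega^1_{L,p}$ are independent and uniform in $[-1,1]$. Let $\Pi$ be the nearest point projection onto $M$ and $\psi:=\Pi\circ(\mathrm{id}+V)$. The series converges in every $C^k$ norm. So $\psi$ ranges over a compact subset of $\Diff^\infty(M)$, which tends to the identity as $\eta\to0$.

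From now on $f_0$ is fixed and $f=f_0\circ\psi$. The maps $F$ are uniformly $C^2$-bounded. Let $\Lambda\ge4$ be a power of $2$ bounding the Lipschitz constants of all the maps $f^{\pm1}$, $F^{\pm1}$. The family has the following transversality property.

\medskip
\noindent{\bf (T)} Let $p\in X_L$ and $z\in N$ with $|\pi z-p|\le\sigma_L$. Given all the coefficients other than $\omega_{L,p}=(\omega^0_{L,p},\omega^1_{L,p})$, the probability that $F(z)$ lies in a given ball of radius $a$ is at most $e^{o(L)}a^D$, uniformly.

\medskip
Indeed, represent $z$ by $v\in T_xM$ with $1\le|v|<e$. The pair $(V(x),DV(x)v)$ has a conditional density at most $C\eta^{-2q}e^{2qL^{3/4}}$ on a small ball of $\RR^{2q}$. The point $F(z)$ is its image by a submersion, taken from a compact family.

\subsection{Frames and tubes}

We call \emph{data} the choice of:
\begin{itemize}
\item a splitting $\RR^D=\RR^{d_u}\times\RR^{d_c}\times\RR^{d_s}$, normed by the maximum of the three Euclidean norms;
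\item positive rationals $\chi,\beta,H,\e$, with $\e$ small, and an integer $\ell_*\ge1$;
\item a partition $\cP$ of $N$ by dyadic cubes of one size, with $\mathrm{diam}\,\cP$ small compared to $\e/\ell_*$;
\item a Markov measure $\mathsf m$ of finite order on $\cP^{\mathbb N}$ with positive rational coefficients.
\end{itemize}
\emph{There are countably many data.} We set $\rho:=e^{-\beta L}$ and call \emph{$\rho$-cubes} the cubes of a grid of side $\rho$ in $\RR^q$. Let $\cW_L$ be the set of words $w$ of length $L$ with $\mathsf m(w)\ge e^{-HL}$. Then $|\cW_L|\le e^{HL}$.

A \emph{frame} at $x\in N$ is a linear isomorphism $\Theta:\RR^D\to T_xN$ with $\|\Theta\|\le1$. Its \emph{size} is $\|\Theta^{-1}\|$. It defines the chart $y\mapsto\zeta=\Theta^{-1}P_x(y-x)$, where $P_x$ is the orthogonal projection onto $T_xN$. Near $x$ we have $|y-y'|\le2|\zeta-\zeta'|$ and $|\zeta-\zeta'|\le\|\Theta^{-1}\||y-y'|$.

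Frames $\Theta_t$ along an orbit segment $(x_t)$ of $F$ are \emph{adapted} if the maps $A_t:=\Theta_{t+1}^{-1}DF(x_t)\Theta_t$ are block diagonal, with
\begin{equation}\label{adapted}
\|(A_t^u)^{-1}\|\le e^{-3\chi},\qquad\|(A_t^c)^{\pm1}\|\le e^{\e},\qquad\|A_t^s\|\le e^{-3\chi}.
\end{equation}
In the charts, $F$ becomes a map $F_t$ fixing $0$, and for small $a$,
\begin{equation}\label{lip}
\mathrm{Lip}(F_t-A_t)\le C\,\|\Theta_{t+1}^{-1}\|\,a\quad\text{on }\{|\Theta_t\zeta|\le a\}.
\end{equation}

Let $I$ be an interval with $L\le|I|\le8L$, and let $J\subset I$ satisfy $|I\setminus J|\le8\e^2L$. A segment $(x_t)_{t\in I}$ is \emph{$J$-regular} if it has adapted frames of sizes at most $\ell_*e^{\e\,\mathrm{dist}(t,J)}$. These sizes are at most $e^{\e L}$. The \emph{tube} of the segment consists of the set $J$, of its $\cP$-word and, for each maximal interval $[a,a+g)$ of $I\setminus J$, of the dyadic cube containing $x_a$ which is $(4\Lambda)^g$ times smaller than those of $\cP$. A word carries at most $e^{2\e L}$ tubes.

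Two segments in one tube are at distance at most $\mathrm{diam}\,\cP$ at the times of $J$, and at most $4^{-g}\,\mathrm{diam}\,\cP$ on a gap of length $g$. Take two segments in the tube of a $J$-regular segment, and let $\zeta_t$ be the difference of their coordinates in its charts. By \eqref{lip}, we have $|\zeta_t|\le1$ and
\begin{equation}\label{near}
|\zeta_{t+1}-A_t\zeta_t|\le\e|\zeta_t|.
\end{equation}
The following cone lemma is proved in the Appendix.

\begin{Lemma}\label{cone}
Suppose that \eqref{adapted} and \eqref{near} hold for a sequence $(\zeta_t)_{0\le t\le n}$.
\begin{enumerate}
\item[(i)] If $|\zeta_t^u|=|\zeta_t|$, then $|\zeta_t|\le e^{-2\chi(n-t)}|\zeta_n|$. Otherwise $|\zeta_t|\le e^{3\e t}|\zeta_0|$.
\item[(ii)] If $|\zeta_t^s|>\max(|\zeta_t^u|,|\zeta_t^c|)$, then $|\zeta_t|\le e^{-2\chi t}|\zeta_0|$. Otherwise $|\zeta_t|\le e^{3\e(n-t)}|\zeta_n|$.
\end{enumerate}
\end{Lemma}

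\subsection{Strategy and Organization of the paper}

A \emph{strong homoclinic orbit} of a periodic orbit $O$ is an orbit, different from $O$, which converges to $O$ exponentially fast in both time directions. The technical core of the paper is the following closing lemma.

\begin{ThmC}
Let $3\le r\le\infty$ and $f_0\in\Diff^r(M)$. For almost every $\psi$ the map $f=f_0\circ\psi$ has the following property. If $f$ has a non-hyperbolic ergodic measure of positive entropy, then $f$ is a $C^r$-limit of diffeomorphisms having a periodic orbit with multiplier $1$ and a strong homoclinic orbit.
\end{ThmC}

Theorem B follows from Theorem C and the next two statements. The first one is a known mechanism (compare \cite{BD08}), whose proof we recall in the Appendix.

\begin{Lemma}\label{sn}
A $C^r$-diffeomorphism, $r\ge3$, having a periodic orbit with multiplier $1$ and a strong homoclinic orbit is a $C^r$-limit of diffeomorphisms with a heterodimensional cycle of coindex one.
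\end{Lemma}

\begin{ThmD}
For $1\le r\le\infty$, a $C^r$-diffeomorphism with a heterodimensional cycle of coindex one is a $C^r$-limit of diffeomorphisms with a robust cycle.
\end{ThmD}

In Section \ref{trans} we show that, almost surely, two $\rho$-cubes are joined by at most a proportion about $\rho^{d_c}$ of the words of $\cW_L$. No measure appears in this statement, so it applies to every measure of the random map. In Section \ref{hubs} we deduce that orbit segments of a measure of positive entropy can be rerouted through a very small set of places, the \emph{hubs}, without changing their ends or the growth of the vector. Two visits to one hub give a short closed pseudo-orbit. In Section \ref{zero} we find one along which the vector does not grow at all. We close it in Section \ref{closing}.

Several ideas come from earlier work. Integrating a transversality estimate over the parameters is the method of \cite{Bi}. Independent perturbations at many places are those of Moreira and Yoccoz \cite{MY}. Long tuples of orbits are used to beat a union bound by Tsujii \cite{Ts}. The role of very short closed pseudo-orbits is familiar from Bressaud and Quas \cite{BQ}. Section \ref{zero} replaces the recurrence theorem of Atkinson \cite{At}, which gives no bound on the time.

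\section{Transversality: orbits with given ends}\label{trans}

Fix data. A \emph{boundary condition} consists of two $\rho$-cubes $B,B'$ meeting $N$, and of an atom of $\cP$ for each $t\in[0,T]\setminus[L,2L)$. A segment $(x_t)_{0\le t\le T}$ satisfies it if $x_0\in B$, $x_T\in B'$, and $x_t$ lies in the prescribed atoms. Its \emph{middle word} is its $\cP$-word on $[L,2L)$.

A tuple $(w_1,\dots,w_j)\in\cW_L^j$ is \emph{scattered} for this boundary condition if there are $J_i$-regular segments $(x^i_t)$ satisfying it, with middle words $w_i$, and times $\tau_i\in J_i\cap[L,2L)$ such that
$$|\pi x^i_{\tau_i}-\pi x^{i'}_t|>10\sigma_L\quad\text{whenever }(i',t)\ne(i,\tau_i).$$

\begin{Proposition}\label{count}
Almost surely, for all data there is $j\ge1$ such that, for all large $L$, every boundary condition has at most $\big(e^{HL+O(\e)L}\rho^{d_c}\big)^j$ scattered $j$-tuples.
\end{Proposition}

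\begin{proof}
By countability we may fix the data. Fix also $j$, $L$ and a boundary condition. To a scattered tuple we attach the tubes of its segments, the times $\tau_i$, and points $p_i\in X_L$ with $|\pi x^i_{\tau_i}-p_i|\le\sigma_L$. These points are $8\sigma_L$-separated. There are at most $e^{j(H+3\e)L}$ such choices. We fix one and bound the probability that it is realized.

Condition on all the coefficients except $\omega_{L,p_1},\dots,\omega_{L,p_j}$. Let $\tilde F$ be the map obtained by setting these $j$ coefficients to zero. If the choice is realized, then $F=\tilde F$ near $x^i_t$ for all $t\neq\tau_i$.

Consider the $\tilde F$-segments on $[0,\tau_i]$ which start in $B$, end above $\overline B(p_i,\sigma_L)$, and satisfy on $[0,\tau_i]$ the constraints of the $i$-th tube and of $J_i$-regularity. Let $Z_i^-$ be the set of their last points. Let $Z_i^+$ be the set of first points of the $\tilde F$-segments on $[\tau_i+1,T]$ which end in $B'$ and satisfy the same constraints on that interval. These sets do not depend on the $j$ remaining coefficients, and realization implies
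\begin{equation}\label{meet}
F(Z_i^-)\cap Z_i^+\ne\emptyset\quad\text{for all }i.
\end{equation}

As $\tau_i\in J_i$, each gap of $J_i$ lies on one side of $\tau_i$. So \eqref{near} holds for both families of segments. Use the charts of one segment of the first family. By Lemma \ref{cone}(i), the difference $\zeta$ of two points of $Z_i^-$ satisfies $|\zeta|\le\max(|\zeta^u|,e^{O(\e)L}\rho)$. Hence $Z_i^-$ is a union of $C\rho^{-d_u}$ sets of diameter at most $e^{O(\e)L}\rho$. By Lemma \ref{cone}(ii), $Z_i^+$ is a union of $C\rho^{-d_s}$ such sets. By {\bf (T)}, the $i$-th event in \eqref{meet} has probability at most
$$e^{O(\e)L}\rho^{D-d_u-d_s}=e^{O(\e)L}\rho^{d_c}.$$
It involves only $\omega_{L,p_i}$, so the $j$ events are independent.

The expected number of scattered tuples is thus at most $(e^{HL+O(\e)L}\rho^{d_c})^j$. (This number is measurable, since realization is a projection of a $\sigma$-compact condition.) It exceeds this bound by a factor $e^{j\e L}$ with probability at most $e^{-j\e L}$. There are at most $e^{C'L}$ boundary conditions, where $C'$ depends on the data only. We take $j>(C'+1)/\e$ and apply the Borel--Cantelli lemma.
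\end{proof}

\section{Hubs}\label{hubs}

In the rest of the proof $f$ is fixed and satisfies Proposition \ref{count}, and $\mu$ is a non-hyperbolic ergodic measure of $f$ with positive entropy. We fix an integer $R\ge3$, equal to $r$ if $r<\infty$ and arbitrary otherwise. It is enough to find $C^R$-small perturbations.

\subsection{Setting and choice of the data}

The next lemma collects facts from ergodic theory. It is proved in the Appendix.

\begin{Lemma}\label{ergo}
\begin{enumerate}
\item[(i)] There is an ergodic measure $\nu$ of $F$ with $\pi_*\nu=\mu$ and $\int\varphi\,d\nu=0$.
\item[(ii)] For $\mu$-a.e.\ $x$ and all small $\sigma$, we have $|f^ix-x|>\sigma$ for $0<|i|\le|\log\sigma|^3$.
\item[(iii)] Let $\mathcal R$ be a finite partition of $N$ and $i\in\ZZ$. For $\nu$-a.e.\ $x$, the $\mathcal R$-word of $x$ on $[iL,(i+1)L)$ has measure $e^{-Lh_\nu(F,\mathcal R)+o(L)}$.
\end{enumerate}
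\end{Lemma}

Let $h:=h_\nu(F)$. Fix a finite partition $\cQ$ of $M$ with $h_1:=h_\mu(f,\cQ)>0$. Let $d_u,d_c,d_s$ be the numbers of positive, zero and negative exponents of $\nu$. Take a rational $\chi>0$ such that the non-zero exponents have modulus larger than $4\chi$, and a rational $\beta$ with $0<\beta<\min(\chi,h_1/4D)$. Set
\begin{equation}\label{constants}
\gamma:=\min\Big(1,\frac{h_1}{60\log\Lambda}\Big),\qquad\theta:=\min\Big(\frac{h_1}{10},\frac{\beta\gamma}{4R}\Big).
\end{equation}
Then $\e$ is taken small in terms of all these constants. We use the following results, valid for ergodic measures of $C^2$-diffeomorphisms, with zero exponents allowed.

\begin{ThmE}
There are measurable frames $\Theta(x)$, adapted along $\nu$-a.e.\ orbit, of size at most $\ell(x)$, where $\ell(F^{\pm1}x)\le e^\e\ell(x)$.

There is a measurable partition $\xi$ such that $F^{-1}\xi$ refines $\xi$, $H_\nu(F^{-1}\xi\,|\,\xi)=h$, and for a.e.\ $x$ the atom $\xi(x)$ is a bounded neighborhood of $x$ in its unstable manifold.
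\end{ThmE}

We write $\nu_x^\xi$ for the conditional measures. If $\ell_*$ is large, there is a set $\Gamma$ with $\nu(\Gamma)>1-\e^2/2$ such that for $x\in\Gamma$:
\begin{enumerate}
\item[($\Gamma1$)] $\ell(x)\le\ell_*$;
\item[($\Gamma2$)] if $y\in\xi(x)$, then $|F^{-t}x-F^{-t}y|\le\ell_*e^{-2\chi t}$ for all $t\ge0$;
\item[($\Gamma3$)] if $|F^{-t}x-F^{-t}y|\le\ell_*^{-1}e^{-\chi t/10}$ for all $t\ge0$, then $y\in\xi(x)$;
\item[($\Gamma4$)] Lemma \ref{ergo}(ii) holds at $\pi x$ for all $\sigma\le1/\ell_*$;
\item[($\Gamma5$)] if $y\in\Gamma$ and $|\pi x-\pi y|\le1/\ell_*$, then $\pi x$ and $\pi y$ lie in the same atom of $\cQ$.
\end{enumerate}
Here ($\Gamma2$) and ($\Gamma3$) come from Pesin's unstable manifold theorem, and ($\Gamma5$) from Lusin's theorem. To complete the data we choose $\cP$ and a rational $H\in(h,h+\e)$. Since $h_\nu(F,\cP)<H$, a rational Markov approximation $\mathsf m$ of high order has cross-entropy less than $H$ with respect to $\nu$. We fix such an $\mathsf m$.

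Let $G'_L$ be the set of points $x$ such that:
\begin{enumerate}
\item[(G1)] each interval $[iL,(i+1)L)$, $-1\le i\le6$, contains at most $\e^2L$ times $t$ with $F^tx\notin\Gamma$;
\item[(G2)] the $\cP$-words of $x$ on these intervals belong to $\cW_L$;
\item[(G3)] on $[L,2L)$, the $\cQ$-word of $\pi x$ has measure at most $e^{-(h_1-\e)L}$, and the $(\cP\vee\pi^{-1}\cQ)$-word of $x$ has measure at least $e^{-(h+\e)L}$;
\item[(G4)] $\nu^\xi_x\big((F^{-t}\xi)(x)\big)\le e^{-ht+\e L}$ for $0\le t\le7L$.
\end{enumerate}
By (G1) and ($\Gamma1$), the segment of $x\in G'_L$ on an interval $I\subset[-L,7L)$ with $|I|\ge L$ is $J$-regular, where $J$ is the set of its visits to $\Gamma$. Its tube always refers to this $J$.

Call a sequence of sets $(Y_L)$ \emph{full} if, for $\nu$-a.e.\ $x$ and every $i\in\ZZ$, we have $F^{iL}x\in Y_L$ for all large $L$. The sequence $(G'_L)$ is full. For (G3) this is Lemma \ref{ergo}(iii). The other conditions follow from Birkhoff's theorem, applied for (G4) to the information function of $F^{-1}\xi$ given $\xi$. By the Borel--Cantelli lemma, a sequence stays full if we remove sets of measure at most $e^{-\e L}$.

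The \emph{state} of $x$ is its $\rho$-cube together with the $q\times D$ matrix $\Theta(x)$ rounded to precision $e^{-3\e L}$. There are $e^{O(\e)L}$ rounded matrices. The \emph{start} $\fs(x)$ is the state of $x$ together with its $\cP$-word on $[0,L)$. The \emph{cell} $\fc(x)$ is the state of $x$ together with its $\cP$-word on $[-L,L)$.

\subsection{Counting lemmas}

\begin{Lemma}\label{cells}
At most $e^{O(\e)L}\cN$ cells meet $G'_L$, where $\cN:=e^{2hL}\rho^{-d_c}$.
\end{Lemma}

\begin{proof}
By (G2), the points of $G'_L$ have at most $e^{2hL+O(\e)L}$ tubes on $[-L,L)$. For two points in one tube, Lemma \ref{cone} gives $|\zeta_0|\le\max(|\zeta_0^c|,e^{-2\chi(L-1)})$. Since $\beta<\chi$, the tube meets at most $C\rho^{-d_c}$ $\rho$-cubes at time $0$.
\end{proof}

The next lemma says that knowing the state does not lower the entropy of the future.

\begin{Lemma}\label{future}
There is a full sequence $G_L\subset G'_L$ such that, for $n\in\{4L,7L\}$, every start $\fs$ and every $\cP$-word $w$ on $[L,n)$,
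$$\nu(G_L\cap\fs\cap w)\le\nu(\fs)\,e^{-h(n-L)+O(\e)L}.$$
\end{Lemma}

\begin{proof}
Let $n\in\{L,4L,7L\}$. Cut the intersection of $G'_L$ with an atom of $\xi$ according to the tube on $[0,n)$ and to a grid whose cubes have diameter $e^{-\e L}$. We claim that \emph{each piece has diameter at most $\rho$ and conditional measure at most $e^{-hn+O(\e)L}$}.

Let $x,y$ lie in one piece. By (G1) there is $0<a\le2\e^2L$ with $F^{-a}x\in\Gamma$. Since $F^{-a}y\in\xi(F^{-a}x)$, ($\Gamma2$) gives
\begin{equation}\label{past}
|F^{-t}x-F^{-t}y|\le\ell_*e^{-2\chi(t-a)}\quad\text{for }t\ge a.
\end{equation}
This distance is also at most $\Lambda^te^{-\e L}$. Using the latter bound for $t\le\e L/(2\log\Lambda)$ and \eqref{past} for larger $t$, we see that it is at most $e^{-\e^2L}$ for all $t\ge0$. The frames of $x$ on $[-L,0]$ have size at most $\ell_*e^{\e^3L}$. So the coordinates $\zeta_t$ of $F^ty$ in the charts along $x$ satisfy \eqref{near} on the whole of $[-L,n)$. Lemma \ref{cone}(i) and \eqref{past} with $t=L$ give
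\begin{equation}\label{both}
|F^tx-F^ty|\le2\max\big(e^{-2\chi(n-1-t)},e^{-\chi L}\big)\quad\text{for }-L\le t<n.
\end{equation}
For $t=0$ this bounds the diameter. Next choose $b\in[n-2\e L,n-\e L]$ with $F^bx\in\Gamma$. We use \eqref{both} for $t\le b+L\le8L$, and \eqref{past} for $t>b+L$, where $t-b\ge\max(L,t/8)$. This yields
$$|F^{b-t}x-F^{b-t}y|\le\ell_*^{-1}e^{-\chi t/10}\quad\text{for all }t\ge0.$$
By ($\Gamma3$) the piece lies in $(F^{-b}\xi)(x)$, and (G4) proves the claim.

By the claim for $n=L$ and (G2), the points of $G'_L$ in one atom have at most $e^{hL+C\e L}$ starts. Let $G_L$ be the set of $x\in G'_L$ with $\nu_x^\xi(\fs(x))\ge e^{-hL-(C+1)\e L}$. Then $\nu(G'_L\setminus G_L)\le e^{-\e L}$.

In an atom meeting $G_L\cap\fs\cap w$, this set is covered by $e^{O(\e)L}$ pieces. Its conditional measure is therefore at most $e^{-hn+O(\e)L}$, while that of $\fs$ is at least $e^{-hL-O(\e)L}$. We conclude by integrating over the atoms.
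\end{proof}

Let $Y\subset M$ be finite and $\rho\le\sigma\le10\sigma_L$. A time $\tau\in[L,2L)$ is \emph{$(Y,\sigma)$-private} for $x$ if $F^\tau x\in\Gamma$ and $\mathrm{dist}(\pi F^\tau x,Y)>\sigma$. By ($\Gamma4$), the point $\pi F^\tau x$ is then also at distance larger than $\sigma$ from $\pi F^tx$ for all $t\in[0,T]\setminus\{\tau\}$. The positivity of the entropy is used through the next lemma.

\begin{Lemma}\label{private}
If $|Y|\le\sigma^{-\gamma}$, the points of $G_L$ without $(Y,\sigma)$-private time have at most $e^{(h-h_1/2)L}$ middle words.
\end{Lemma}

\begin{proof}
Cut $[L,2L)$ into at most $2L/k$ blocks of length at most $k:=\lfloor|\log\sigma|/(2\log\Lambda)\rfloor$. For a point $x$ without private time, record:
\begin{itemize}
\item the set $J$ of its visits to $\Gamma$ in $[L,2L)$, and its $\cQ$-symbols outside $J$;
\item for each block meeting $J$, a point of $Y$ within $\sigma$ of $\pi F^tx$, where $t$ is the first time of $J$ in the block.
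\end{itemize}
Two points with the same record have projections $2\sqrt\sigma$-close at all times of $J$. By ($\Gamma5$) they have the same $\cQ$-word on $[L,2L)$. By the choice of $\gamma$, there are at most $e^{O(\e)L}\sigma^{-2\gamma L/k}\le e^{h_1L/10+O(\e)L}$ records.

By (G3), these $\cQ$-words have total measure at most $e^{-9h_1L/10+O(\e)L}$. Distinct middle words give disjoint $(\cP\vee\pi^{-1}\cQ)$-words above their union, each of measure at least $e^{-(h+\e)L}$. The bound follows.
\end{proof}

\begin{Lemma}\label{middle}
For any start $\fs$ and cell $\fc$, the points of $G_L\cap\fs\cap F^{-T}\fc$ have at most $e^{hL+O(\e)L}\rho^{d_c}$ middle words.
\end{Lemma}

\begin{proof}
These points satisfy one boundary condition. Let $m$ be the number of their middle words, and choose one point for each word. Let $j$ be given by Proposition \ref{count}. A $j$-tuple of words is scattered if each of its points has a $(Y,10\sigma_L)$-private time, where $Y$ is the projection of the $j-1$ other segments. By Lemma \ref{private}, this fails for at most $jm^{j-1}e^{(h-h_1/2)L}$ tuples.

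If $m\ge2je^{(h-h_1/2)L}$, there are at least $m^j/2$ scattered tuples, and Proposition \ref{count} gives the bound. Otherwise the bound holds because $\rho^{d_c}\ge e^{-h_1L/4}$.
\end{proof}

\subsection{Links and hubs}

For each $\rho$-cube $B$ meeting $N$, let $\vartheta_B\in[0,1)$ represent the value of $\vartheta$ at some point of $B$. If $x\in B$ and $F^tx\in B'$, there is a unique integer $k_t(x)$ such that
\begin{equation}\label{weight}
|\varphi_t(x)+\vartheta_B-\vartheta_{B'}-k_t(x)|\le C\rho.
\end{equation}
Being integers, these numbers satisfy exactly $k_{t+t'}(x)=k_t(x)+k_{t'}(F^tx)$.

A \emph{passage} is a point $x\in G_L\cap F^{-T}G_L$. Its \emph{transition} is the triple $(\fs(x),\fc(F^Tx),k_T(x))$. A transition has an initial state, a final state and a \emph{weight} $k_T(x)$. It is a \emph{link} if its passages have at least $e^{(h-h_1/3)L}$ distinct middle words.

\begin{Proposition}\label{hub}
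There is a set $G$ with $\nu(G)>0$ such that, for every large $L$, there is a set of at most $e^{O(\e)L}$ cells meeting $G_L$, called {\bf hubs}, with the following property. For $x\in G$ we have $F^{\pm T}x\in G_L$, and there are a hub $\fh(x)$ and links $e^-(x)$, $e^+(x)$, measurable in $x$, such that:
\begin{itemize}
\item $e^-(x)$ goes from the state of $F^{-T}x$ to the state of $\fh(x)$;
\item $e^+(x)$ goes from the state of $\fh(x)$ to the state of $F^Tx$;
\item the weights of $e^-(x)$ and $e^+(x)$ add up to $k_{2T}(F^{-T}x)$.
\end{itemize}
\end{Proposition}

\begin{proof}
The functions $k_T$ and $k_{2T}$ take at most $CL$ values. The transition and the middle word of a passage determine its word on $[L,4L)$. By Lemmas \ref{cells} and \ref{future}, the passages whose transition is not a link have measure at most
$$\sum_\fs\nu(\fs)\;\cN\,e^{(h-h_1/3)L}\,e^{-3hL+O(\e)L}=\rho^{-d_c}e^{-h_1L/3+O(\e)L}\le e^{-\e L}.$$
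Let $E_L$ be the set of $y$ such that $y$ and $F^Ty$ are passages whose transitions are links. The sequence $(E_L)$ is full.

The \emph{type} of $y\in E_L$ is $(\fs(y),\fc(F^{2T}y),k_{2T}(y))$, and its \emph{midpoint} is $\fc(F^Ty)$. Given the type and the midpoint, the word of $y$ on $[L,7L)$ is determined by the middle words of $y$ and $F^Ty$. By Lemmas \ref{middle} and \ref{future}, the points of $E_L$ with given type and midpoint have measure at most
$$\big(e^{hL}\rho^{d_c}\big)^2\,\nu(\fs)\,e^{-6hL+O(\e)L}=\nu(\fs)\,\cN^{-2}e^{O(\e)L}.$$
There are at most $e^{O(\e)L}\cN$ types with a given start. So, if $C_1$ is a large constant, the types with fewer than $e^{-C_1\e L}\cN$ midpoints have total measure at most $e^{-\e L}$. Removing them leaves a full sequence $(E'_L)$.

For each remaining type, the midpoints form a proportion at least $e^{-O(\e)L}$ of the cells meeting $G_L$. The number of types is at most exponential in $L$. Hence a random sample of $e^{O(\e)L}$ of these cells contains a midpoint of every remaining type, with positive probability. The hubs are such a sample.

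Let $G$ be the set of $x$ with $F^{-T}x\in E'_L$ for all $L\ge L_0$. It has positive measure if $L_0$ is large. For each remaining type choose a point $y\in E_L$ of this type whose midpoint is a hub. If $F^{-T}x$ has this type, we let $\fh(x)$ be the midpoint of $y$, and $e^-(x)$, $e^+(x)$ be the transitions of $y$, $F^Ty$.
\end{proof}

\section{Loops of weight zero}\label{zero}

An \emph{arc} is an orbit segment $x,\dots,F^nx$, $n\ge0$, with both ends in $G_L$. It has length $n$ and weight $k_n(x)$. Links have length $T$. A \emph{loop} is a non-empty cyclic sequence in which links and arcs alternate, and each final state is the next initial state. Its length and its weight are the sums of those of its terms.

\begin{Proposition}\label{loop}
For infinitely many $L$ there is a loop of weight $0$ and length at most $e^{\theta L}$.
\end{Proposition}

\begin{proof}
Suppose that there is none for large $L$. We show that the Birkhoff sums of $\varphi$ then drift linearly.

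\medskip\noindent{\bf Step 1: Weights cannot cancel.}
Let $F_G$ be the first return map to $G$. It is ergodic for the normalized restriction $\nu_G$ of $\nu$. For $x\in G$ let $0=t_0<t_1<\cdots$ be its visits to $G$, and put $x_i:=F^{t_i}x$ and $S_i:=\varphi_{t_i}(x)$. Then $\int S_1\,d\nu_G=0$.

Let $\kappa_i$ be the sum of $k_{t_i-T}(x)$ and of the weight of $e^-(x_i)$. Then $|\kappa_i-S_i|\le CL$. If $a<b$ are multiples of $8L$, then $t_b-t_a\ge2T$. The link $e^+(x_a)$, the arc from $F^Tx_a$ to $F^{-T}x_b$ and the link $e^-(x_b)$ form a path from $\fh(x_a)$ to $\fh(x_b)$. It has length $t_b-t_a$, and by Proposition \ref{hub} its weight is $\kappa_b-\kappa_a$. Such paths can be concatenated at a common hub, using an arc of length $0$.

Call $[a,b]$ an \emph{$L$-return} if $a<b$ are multiples of $8L$ and $\fh(x_a)=\fh(x_b)$. Let $[a,b]$ be an $L$-return with $t_b-t_a\le e^{\theta L/4}$, containing $L$-returns $[a_i,b_i]$ with disjoint interiors. We claim that
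\begin{equation}\label{add}
|\kappa_b-\kappa_a|\ge\sum_i|\kappa_{b_i}-\kappa_{a_i}|,\qquad\text{and}\qquad|\kappa_{b_i}-\kappa_{a_i}|\ge1\text{ for all }i.
\end{equation}
The second inequality holds because the weights are non-zero integers. For the first one, cut $[a,b]$ at all the $a_i,b_i$ and concatenate the corresponding paths. We get a loop $\lambda$ of weight $k=\kappa_b-\kappa_a\neq0$. It splits into the loops of the $[a_i,b_i]$ and, possibly, one loop made of the remaining paths. Each of these shares a hub with $\lambda$. Suppose that one of them, $\lambda'$, has a weight $k'$ with $kk'<0$. Then $|k'|$ copies of $\lambda$ and $|k|$ copies of $\lambda'$ form a loop of weight $0$. Weights are at most $C$ times lengths, so its length is at most $Ce^{\theta L/2}$. This is excluded. All the weights thus have the sign of $k$, which proves \eqref{add}.

\medskip\noindent{\bf Step 2: From one scale to the next.}
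Put $K_L:=2^{\alpha L}$, where $\alpha$ is a negative power of $2$, depending only on $\theta$, such that $K_L^3\le e^{\theta L/4}$. Then $K_{2L}=K_L^2$, and $16L$ divides $K_L$ for large $L$. Since $\e$ is small, there are at most $K_L^{1/20}$ hubs at scale $L$. Define
$$W_L(x):=\max\sum_i|S_{b_i}-S_{a_i}|,\qquad v_L:=\int\min\Big(1,\frac{W_L}{K_L}\Big)d\nu_G,$$
where the maximum is over the families of at most $K_L^{1/10}$ $L$-returns in $[0,K_L]$ with disjoint interiors.

Write $K=K_L$ and cut $[0,K^2]$ into $K$ windows of length $K$. Label each multiple $a$ of $K$ by the two hubs of $x_a$ at the scales $L$ and $2L$. There are at most $K^{1/5}=K_{2L}^{1/10}$ labels. Start with $a=0$, let $b$ be the last multiple of $K$ in $[0,K^2]$ with the label of $a$, select $[a,b]$ if $b>a$, and start again from $b+K$. No label is used twice. So we select at most $K^{1/5}$ intervals, and they cover all the windows but at most $K^{1/5}$. Each of them is both an $L$-return and a $2L$-return.

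By Kac's formula and Markov's inequality, $t_{K^2}\le K^3$ outside a set of $\nu_G$-measure at most $1/(K\nu(G))$. When this holds, \eqref{add} applies in each selected interval. We use it in two ways.

First, in the $i$-th window, if it is covered, we take a family realizing $W_L(x_{iK})$. This gives
$$W_{2L}(x)\ge\sum_{i\text{ covered}}\big(W_L(x_{iK})-CLK^{1/10}\big)-CLK^{1/5}.$$
Replace each $W_L$ by $\min(K,W_L)$, divide by $K^2$ and integrate. We obtain
\begin{equation}\label{mono}
v_{2L}\ge v_L-K_L^{-1/2}.
\end{equation}
Second, by the pigeonhole principle each window contains at least $\lfloor K^{19/20}/8L\rfloor$ $L$-returns with disjoint interiors. Each contributes at least $1$ to \eqref{add}. So $W_{2L}(x)\ge(K-K^{1/5})\lfloor K^{19/20}/8L\rfloor-CLK^{1/5}$, and
\begin{equation}\label{base}
v_{2L}\ge K_L^{-1/10}.
\end{equation}
We apply \eqref{base} at one large scale $L$ and \eqref{mono} at all the following ones. The total loss is at most $2K_L^{-1}$. Hence $\liminf v_L>0$.

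\medskip\noindent{\bf Step 3: Contradiction.}
Let $\delta>0$. Since $F_G$ is ergodic and $S_1$ has mean zero, we can write $S_1=u\circ F_G-u+u'$ with $u$ bounded and $\|u'\|_{L^1}\le\delta$. Then
$$W_L\le2K_L^{1/10}\|u\|_\infty+\sum_{0\le i<K_L}|u'|\circ F_G^i.$$
So $\limsup v_L\le\delta$ for every $\delta>0$, contradicting Step 2.
\end{proof}

\section{Closing: Proof of Theorem C}\label{closing}

We need a shadowing lemma which allows a center direction. It is proved in the Appendix.

\begin{Lemma}\label{shadow}
Let $I$ be an interval, and let $m$ be a point or an infinite end of $I$. Let $(w_t)_{t\in I}$ be positive, with $w_{t+1}=e^{10\e}w_t$ for $t\ge m$ and $w_{t+1}=e^{-10\e}w_t$ for $t<m$. Let $F_t$ be maps defined on $\{|\zeta|\le w_t\}$, such that $|F_t(0)|\le\e w_t$ and $\mathrm{Lip}(F_t-A_t)\le\e$, where the $A_t$ are block diagonal and satisfy \eqref{adapted}. Then there is a sequence $(\zeta_t)_{t\in I}$ with $\zeta_{t+1}=F_t(\zeta_t)$ and $|\zeta_t|\le w_t$.
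\end{Lemma}

Take a loop given by Proposition \ref{loop}, with $L$ large, and let $e_1,\dots,e_j$ be its links. Put $\sigma:=e^{-2\theta L/\gamma}$. By \eqref{constants},
\begin{equation}\label{sizes}
\sigma^{-R}\le\rho^{-1/2},\qquad e^{\theta L}\le\rho^{-1/8}.
\end{equation}

\medskip\noindent{\bf Step 1: Choice of the passages.}
Add a second copy $e_0$ of the link $e_1$. For each $0\le i\le j$, fix one passage of $e_i$ for each of its middle words, and choose $y^i$ among them uniformly and independently. Let $Y_i$ be the projection of all the arcs and of the segments $(F^ty^{i'})_{0\le t\le T}$, $i'\ne i$. Then $|Y_i|\le3e^{\theta L}\le\sigma^{-\gamma}$. By Lemma \ref{private} and the definition of a link, $y^i$ has no $(Y_i,\sigma)$-private time with probability at most $e^{-h_1L/6}$. Since $j+1\le e^{h_1L/10}$, we can choose the passages so that each $y^i$ has a private time $\tau_i$.

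Let $U_i\subset M$ be the ball of radius $\sigma/3$ around $\pi F^{\tau_i}y^i$. These balls are disjoint. The projections of all the other points of the arcs and passages are at distance at least $\sigma/2$ from them.

Concatenate the segments of $y^1,\dots,y^j$ and the arcs, each without its last point. We get a periodic sequence $(x_t)_{t\in\ZZ}$ with $x_0=y^1$, whose period $n$ is the length of the loop. For each $t$, either $x_{t+1}=Fx_t$, or these two points lie in $G_L$ and have the same state. In the second case we call $t$ a \emph{junction}.

Let $F_t$ be the map $F$ read in the charts of $\Theta(x_t)$ and $\Theta(x_{t+1})$, and let $A_t:=\Theta(Fx_t)^{-1}DF\,\Theta(x_t)$. At a junction, the frames $\Theta(Fx_t)$ and $\Theta(x_{t+1})$ have size at most $e^{\e L}$ and differ by at most $Ce^{-3\e L}$. So, within distance $C\sqrt\rho$ of $x_{t+1}$, the change of charts has derivative $Ce^{-2\e L}$-close to the identity. Since $\|A_t\|\le\Lambda e^{\e L}$, we get at a junction
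\begin{equation}\label{junction}
|F_t(0)|\le Ce^{\e L}\rho,\qquad\mathrm{Lip}(F_t-A_t)\le\e\ \text{ on }\{|\zeta|\le\sqrt\rho\}.
\end{equation}

\medskip\noindent{\bf Step 2: A periodic orbit.}
Let $I$ be the time interval which starts just after the private time of one passage and ends at the private time of the next one. It contains one arc, on a time interval $[a,b]$. Put
$$m:=\lfloor(a+b)/2\rfloor,\qquad w_t:=\rho^{0.9}e^{10\e(|t-m|-(b-m))}.$$
Then $w_t\le\rho^{0.8}$ on $I$, and $w_t\ge\rho^{0.9}/2$ at the junctions. Along the passages, the frames have size at most $e^{\e L}$. At a time of the arc at distance $k$ from $\{a,b\}$, they have size at most $e^{\e L+\e k}$, while $w_t\le\rho^{0.9}e^{-10\e k}$. By \eqref{lip} and \eqref{junction}, Lemma \ref{shadow} applies. It gives a true orbit of $F$ on $I$ which is $2\rho^{0.8}$-close to $(x_t)$.

Doing this for each arc, we obtain an $n$-periodic sequence $(z_t)$ in $N$. It satisfies $z_{t+1}=Fz_t$ except at the private times, where $|F^{-1}z_{t+1}-z_t|\le C\rho^{0.8}$. At the private time of $y^i$, cut off an affine map in a local chart of $M$. This gives a smooth diffeomorphism $\psi_i$, supported in $U_i$, whose derivative sends $z_t$ to $F^{-1}z_{t+1}$. By \eqref{sizes}, its $C^R$-distance to the identity is at most $C\rho^{0.8}\sigma^{-R}\le C\rho^{0.3}$.

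Let $g:=f\circ\psi_1\circ\dots\circ\psi_j$. Then $(z_t)$ is a periodic orbit of the lift of $g$. Its projection $O$ visits $U_1$ once per period, so $O$ has minimal period $n$.

\medskip\noindent{\bf Step 3: The multiplier.}
Let $v\in TM$ represent $z_0$. By the definition of $N$, we have $Dg^n(v)=e^kv$ for some integer $k$. At each step, the logarithmic growth of the vector differs from $\varphi(x_t)$ by at most $C\rho^{0.8}$. Sum \eqref{weight} over the passages and arcs. The terms $\vartheta_B$ cancel and the loop has weight $0$, so $|\sum_{0\le t<n}\varphi(x_t)|\le Cn\rho$. Hence $|k|\le Cn\rho^{0.8}<1$ by \eqref{sizes}. Thus $k=0$, and $O$ has multiplier $1$.

\medskip\noindent{\bf Step 4: A strong homoclinic orbit.}
Consider the sequence equal to $F^ty^0$ for $0\le t<T$, and to $z_t$ for all other $t\in\ZZ$. For $0\le t<T$ use the charts along $y^0$. For the other times use the charts at $x_t$, translated so that $z_t$ is the origin. Read the lift of $g$ in these charts. The resulting maps fix $0$, except at $t=-1$ and $t=T-1$. At these two times they move $0$ by at most $Ce^{\e L}\rho^{0.8}$, because $y^0$ and $y^1$ have the same transition.

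We apply Lemma \ref{shadow} twice:
\begin{itemize}
\item on $(-\infty,\tau_0]$, with $m=-\infty$ and $w_t=\rho^{0.7}e^{10\e t}$;
\item on $[\tau_0+1,+\infty)$, with $m=+\infty$ and $w_t=\rho^{0.7}e^{-10\e(t-T)}$.
\end{itemize}
The frames have size at most $e^{\e L+\e\,\mathrm{dist}(t,[0,T])}$, and the translations are bounded by the weights of Step 2. So the Lipschitz condition follows from \eqref{lip} and \eqref{junction} as before. At the private times of $O$ there is an additional error, at most $Ce^{\e L}\rho^{0.3}$, because $g$ replaces $f$. It is smaller than $\e/2$.

Projecting to $M$, we get two half-orbits $(p_t)_{t\le\tau_0}$ and $(p_t)_{t>\tau_0}$ of $g$. They are $C\rho^{0.6}$-close to the projection of our sequence, and they converge to $O$ exponentially fast. Only $p_{\tau_0}$ lies in $U_0$, and $O$ avoids $U_0$. Both $p_{\tau_0}$ and $g^{-1}(p_{\tau_0+1})$ are $C\rho^{0.6}$-close to the center of $U_0$. Send the first point to the second by a smooth diffeomorphism $\psi_0$ supported in $U_0$, at $C^R$-distance at most $C\rho^{0.6}\sigma^{-R}\le C\rho^{0.1}$ from the identity.

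For $g\circ\psi_0$, the orbit $O$ is periodic with multiplier $1$, and $(p_t)_{t\in\ZZ}$ is a strong homoclinic orbit. As $L\to\infty$, these maps tend to $f$ in the $C^R$-topology. This proves Theorem C, and therefore Theorems B and A. \qed

\section{Appendix}

\subsection*{Proofs of Lemmas \ref{cone} and \ref{shadow}}

\begin{proof}[Proof of Lemma \ref{cone}]
The central and stable components of $\zeta_{t+1}$ are always at most $(e^\e+\e)|\zeta_t|$. If $|\zeta_t^u|=|\zeta_t|$, then $|\zeta_{t+1}^u|\ge(e^{3\chi}-\e)|\zeta_t|$. So this equality persists at all later times, and the norm is multiplied by at least $e^{2\chi}$ at each step. If it fails at time $t$, it fails at all earlier times, and up to time $t$ the norm is multiplied by at most $e^\e+\e\le e^{3\e}$ at each step. This is (i).

If the inequality in (ii) fails at time $t$, then
$$\max(|\zeta^u_{t+1}|,|\zeta^c_{t+1}|)\ge(e^{-\e}-\e)|\zeta_t|\ge(e^{-3\chi}+\e)|\zeta_t|\ge|\zeta_{t+1}^s|.$$
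So it fails at all later times, and the norm is multiplied by at least $e^{-3\e}$ at each step. If it holds at time $t$, it holds at all earlier times, and up to time $t$ the norm is multiplied by at most $e^{-3\chi}+\e\le e^{-2\chi}$ at each step.
\end{proof}

\begin{proof}[Proof of Lemma \ref{shadow}]
Write $E_i:=F_i-A_i$. For a sequence $\zeta$ with $|\zeta_t|\le w_t$, define a sequence $\tilde\zeta$ by
$$\tilde\zeta^s_t:=\sum_{i<t}A^s_{t-1}\cdots A^s_{i+1}E_i^s(\zeta_i),\qquad\tilde\zeta^u_t:=-\sum_{i\ge t}(A_i^u\cdots A_t^u)^{-1}E_i^u(\zeta_i),$$
where $i,i+1\in I$. For $\tilde\zeta^c_t$ use the first formula with $m\le i<t$ if $t\ge m$, and the second one with $t\le i<m$ if $t<m$.

We have $|E_i(\zeta_i)|\le2\e w_i$. So the stable and unstable components are at most $2\e w_t\sum_{k\ge0}e^{-3\chi k+10\e(k+1)}$, and the central one is at most $2\e w_t\sum_{k\ge0}e^{\e(k+1)-10\e k}$. Both bounds are less than $w_t/2$. The same sums show that $\zeta\mapsto\tilde\zeta$ is a contraction for the norm $\sup_t|\zeta_t|/w_t$. Its fixed point is the required sequence.
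\end{proof}

\subsection*{Proof of Lemma \ref{ergo}}

(i) Let $N_0\subset N$ be given by the non-zero vectors of the Oseledets bundle of $\mu$ with exponent $0$. Lift $\mu$ by a measurable section of $N_0$, and take a limit of the averages of its iterates. This is an invariant measure projecting to $\mu$. It is carried by $N_0$, because by Lusin's theorem $N_0$ is closed above compact sets of measure close to $1$. Almost every ergodic component projects to $\mu$ and is carried by $N_0$, where $\varphi_t/t\to0$. Any such component can be taken as $\nu$.

(ii) Take a partition of $M$ by a fine grid, of entropy $h'>0$. By Fubini's theorem we can translate the grid so that the measures of the $e^{-t}$-neighborhoods of its walls are summable in $t\in\mathbb N$. By the Borel--Cantelli lemma, for a.e.\ $x$ there is $c(x)>0$ such that $f^tx$ is at distance at least $c(x)e^{-t}$ from the walls for all $t\ge0$. So, for small $\sigma$, a point $\sigma$-close to $x$ has the same word as $x$ on $[0,k)$, where $k=\lfloor|\log\sigma|/(2\log(e\Lambda))\rfloor$. By the theorem of Ornstein and Weiss \cite{OW}, the first return of $x$ to this word takes a time $e^{kh'+o(k)}$, which is larger than $|\log\sigma|^3$. Negative times are treated with $f^{-1}$.

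(iii) Let $h'=h_\nu(F,\mathcal R)$ and $\delta>0$. Using $F^{-1}$ if needed, assume $i\ge0$. Take a Markov measure of cross-entropy less than $h'+\delta$. By Birkhoff's theorem, the word of a.e.\ $x$ on $[iL,(i+1)L)$ eventually belongs to a set of at most $e^{(h'+\delta)L}$ words. Those of measure less than $e^{-(h'+2\delta)L}$ have total measure at most $e^{-\delta L}$. The Borel--Cantelli lemma gives the lower bound.

Call a word of length $L$ heavy if its measure is at least $e^{-(h'-(2i+2)\delta)L}$. By the Shannon--McMillan--Breiman theorem, eventually the word of $x$ on $[0,iL)$ has measure at least $e^{-(h'+\delta)iL}$, and its word on $[0,(i+1)L)$ has measure at most $e^{-(h'-\delta)(i+1)L}$. The points with these two properties whose last block is heavy have measure at most
$$e^{(h'+\delta)iL}\,e^{(h'-(2i+2)\delta)L}\,e^{-(h'-\delta)(i+1)L}=e^{-\delta L}.$$
The Borel--Cantelli lemma gives the upper bound. \qed

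\subsection*{Proof of Lemma \ref{sn}}

Let $O$ be the periodic orbit and $p$ a point of the strong homoclinic orbit. Then $p$ belongs to the strong unstable and strong stable manifolds of $O$, associated with the multipliers of modulus $>1$ and $<1$. These manifolds have continuations, close on compact parts, for nearby periodic orbits of the same period of nearby maps. Fix a small ball $U$ around $p$ whose closure avoids $O$ and the rest of the orbit of $p$.

By an arbitrarily small perturbation near $O$, we make $1$ a simple multiplier and the only one on the unit circle, with a non-zero quadratic term on the center manifold. Unfolding this saddle-node gives two hyperbolic periodic orbits $O_1,O_2$ close to $O$, with $\dim W^u(O_2)=\dim W^u(O_1)+1$. The center manifold contains an arc of $W^u(O_2)\cap W^s(O_1)$.

The continuations of the strong manifolds give points $p_1\in W^u(O_1)$ and $p_2\in W^s(O_2)$ arbitrarily close to $p$. The negative iterates of $p_1$ and the positive iterates of $p_2$ avoid $U$. Compose the map on the right with a diffeomorphism close to the identity, supported in $U$, which sends $p_1$ to $p_2$. Then $W^u(O_1)$ meets $W^s(O_2)$, and the other connection is unchanged. \qed

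\end{document}
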